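# The compressible Euler limit of the Boltzmann equation in arbitrary smooth bounded domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We justify the compressible Euler limit of the hard-sphere Boltzmann equation with specular reflection in every smooth bounded domain of $\mathbb R^3$, convex or not. The result holds for prepared data, for every smooth Euler solution, and as long as that solution stays smooth. We identify the viscous layer and obtain the sharp convergence rates. This solves the general-domain problem posed by Guo, Huang and Wang. We also prove an a priori estimate for unprepared data, which removes the cubic-moment hypothesis from the relative entropy method. It requires only a bound in some $L^p$ with $p>1$.

## 1. Introduction

### 1.1. Setting

Let $\Omega\subset\mathbb R^3$ be a bounded domain with $C^\infty$ boundary, and let $d(x)=\operatorname{dist}(x,\partial\Omega)$. In a collar $\{d\le d_0\}$, let $n=\nabla d$ be the inward normal and $y(x)$ the nearest boundary point. Put $R_xv=v-2(v\cdot n)n$ and $D=\partial_t+v\cdot\nabla_x$. With Knudsen number $\varepsilon$, we study

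$$DF=\varepsilon^{-1}Q(F,F),\qquad F(t,x,v)=F(t,x,R_xv)\quad(x\in\partial\Omega),\tag{1}$$

where

$$Q(F,G)=\frac12\iint B\,(F'G'_*+G'F'_*-FG_*-GF_*)\,d\omega\,dv_*,\qquad B=|(v-v_*)\cdot\omega| .$$

The gain and loss parts are denoted $Q^\pm$. We write $\Delta\psi=\psi'+\psi'_*-\psi-\psi_*$ and

$$\|g\|_a=\operatorname{ess\,sup}e^{a|v|^2}|g|,\qquad \mathfrak h(F|G)=F\log\frac FG-F+G,\qquad H(F|G)=\iint\mathfrak h\,dx\,dv .$$

Recall that $\mathfrak h(F|G)\ge(\sqrt F-\sqrt G)^2$. A *solution* of (1) is a function $F\ge0$, with $\sup_t\|F(t)\|_a<\infty$ for some $a>0$, that satisfies (1) in integrated form along almost every billiard trajectory.

For $U=(\rho,u,T)$ set

$$c=\frac{v-u}{\sqrt T},\qquad m(c)=(2\pi)^{-3/2}e^{-|c|^2/2},\qquad M_U=\rho T^{-3/2}m(c).$$

Also set $p=\rho T$, $D_u=\partial_t+u\cdot\nabla$ and $\Sigma(u)=\nabla u+\nabla u^{\mathsf T}-\frac23(\operatorname{div}u)I$.

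Throughout, $U^0$ is a $C^\infty$ solution on $[0,\tau]\times\overline\Omega$, with $\rho^0,T^0>0$, of the Euler system

$$D_u\rho+\rho\operatorname{div}u=0,\quad \rho D_uu+\nabla p=0,\quad \tfrac32D_uT+T\operatorname{div}u=0,\quad u\cdot n|_{\partial\Omega}=0 .$$

We write $M^0=M_{U^0}$. We fix a smooth cutoff $0\le\zeta\le1$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

### 1.2. Previous results

Without boundaries, the limit $F\to M^0$ was proved by Caflisch [C]. Guo, Jang and Jiang [GJJ] gave an $L^2$–$L^\infty$ proof when $\max T^0<2\min T^0$. Under the same restriction, Guo, Huang and Wang [GHW] treated the half-space with specular reflection. They called the case of a general smooth domain "a very important open problem". Jiang, Luo and Tang [JLT] treated other reflection laws, again in the half-space.

To my knowledge, the only result with a curved wall is that of Huang, Ouyang and Wang [HOW], for the two-dimensional disk and with the same temperature restriction. The obstacle is the Knudsen layer. It is singular at grazing velocities, and curvature forces one to differentiate it in $v$.

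For general data the natural tool is the relative entropy method [Y]. For the full Euler system it is obstructed by the heat flux, a cubic moment that entropy does not control [SR, Ch. 6]. The known results concern isentropic models [BV] or assume moment bounds. For example, Alves [A] treats the BGK model assuming a uniform sixth moment and uniform pointwise bounds on the velocity, the temperature and its inverse.

### 1.3. Results

**Theorem 1.** Fix $0<a<1/(2\max T^0)$. There are constants $\varepsilon_0,\eta,C>0$ and positive functions $\Phi^\varepsilon$, with $\sup_t\|\Phi^\varepsilon-M^0\|_a\le C\sqrt\varepsilon$, such that the following holds for $\varepsilon\le\varepsilon_0$.

**(a)** Let $F_{\rm in}\ge0$ satisfy

$$\mathfrak e:=\|F_{\rm in}-\Phi^\varepsilon(0)\|_a+\varepsilon^{-3/2}H(F_{\rm in}|\Phi^\varepsilon(0))^{1/2}\le\eta .$$

Then (1) has a unique solution on $[0,\tau]$ with datum $F_{\rm in}$. For all $t\le\tau$,

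$$\|F-M^0\|_a\le C(\mathfrak e+\sqrt\varepsilon),\qquad H(F|\Phi^\varepsilon)\le C\big(H(F_{\rm in}|\Phi^\varepsilon(0))+\varepsilon^4\big).$$

**(b)** Uniformly in $t$, in $L^2(\Omega\times\mathbb R^3)$,

$$F=M^0+\sqrt\varepsilon\,\zeta(d/d_0)\,M^0\Big[\frac{w_1\cdot c}{\sqrt{T^0}}+\theta_1\frac{|c|^2-5}{2T^0}\Big]+O(\varepsilon).$$

Here $(w_1,\theta_1)(t,y,z)$, evaluated at $z=d/\sqrt\varepsilon$, is a rapidly decreasing solution of the linear layer system (14) below, with

$$\partial_zw_1=-(\Sigma(u^0)n)_{\tan},\qquad\partial_z\theta_1=-\partial_nT^0\qquad\text{at }z=0.\tag{2}$$

In particular $\|F-M^0\|_{L^2}\le C\varepsilon^{3/4}$. At any time at which the data (2) are not identically zero, the rates $\varepsilon^{3/4}$ in $L^2$ and $\varepsilon^{1/2}$ in $\|\cdot\|_a$ are also lower bounds as $\varepsilon\to0$.

**(c)** If $U^0(0)$ is constant near $\partial\Omega$, no preparation is needed: $\Phi^\varepsilon$ can be chosen so that $F_{\rm in}=M^0(0)$ has $\mathfrak e\le C\sqrt\varepsilon$.

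There is no assumption on the shape of $\Omega$, the size of $U^0$ or the ratio of temperatures.

**Theorem 2.** Let $p>1$. There is $C=C(\Omega,U^0,p)$ with the following property. Every solution of (1) on $[0,t_*]\subset[0,\tau]$ with $E:=H(F(0)|M^0(0))+\varepsilon\le1$ satisfies

$$\sup_{t\le t_*}H(F|M^0)\le CE\exp\Bigg(C\sqrt{\log\frac{2+\|F\|_{L^p([0,t_*]\times\Omega\times\mathbb R^3)}}{E}}\Bigg).$$

Thus, if $E\to0$ and $\|F\|_{L^p}\le E^{-N}$ for some fixed $N$, then $H(F|M^0)\le E^{1-o(1)}$. The estimate uses no uniform bound on any moment beyond the energy, and none on the macroscopic fields. Theorem 2 is an a priori estimate: for general unprepared data we prove neither existence on $[0,\tau]$ nor the $L^p$ bound.

**Corollary 3 (acoustic limit).** Let $(\varrho,\mathfrak u,\vartheta)$ solve the Euler system linearized at $(1,0,1)$, with $\mathfrak u\cdot n=0$ on $\partial\Omega$ and data in $C_c^\infty(\Omega)$. Fix $\tau>0$ and $0<a<\frac12$. For all small $\delta,\varepsilon>0$, the solution of (1) with datum $M_{(1,0,1)+\delta(\varrho,\mathfrak u,\vartheta)(0)}$ exists on $[0,\tau]$, and

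$$\Big\|\frac{F-m(v)}\delta-m(v)\Big(\varrho+v\cdot\mathfrak u+\frac{|v|^2-3}2\vartheta\Big)\Big\|_a\le C(\delta+\sqrt\varepsilon).$$

No relation between $\delta$ and $\varepsilon$ is needed, whereas [GHW] requires $\sqrt\varepsilon\ll\delta$.

### 1.4. Method

We never construct a Knudsen layer. An exact entropy identity gives nonlinear stability as soon as the relative entropy is small compared with $\varepsilon^3$, the volume of a mean-free-path cube. A parity argument shows that the Chapman–Enskog expansion misses the boundary condition by only $O(\varepsilon^2)$. Removing this mismatch with a cutoff costs entropy $O(\varepsilon^4)$, which is below the threshold.

Several ingredients come from earlier work:

- The passage from $L^2$ to $L^\infty$ follows Guo [G], with the single-bounce rescaling of Guo, Jung and Zhou [GJZ].
- Relative entropy between two non-equilibrium solutions was used for the Landau equation by Tabary [T].
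- Theorem 2 weights the entropy by the temperature, as is done in continuum thermodynamics [D, BF]. It also uses a relaxation estimate of Golse and Saint-Raymond [GS].

We use three standard facts.

**(F1)** The billiard flow in $\Omega$ preserves Lebesgue measure and $|v|$. Almost every trajectory is defined for all time and has locally finitely many reflections, all transversal [CFS, Ch. 6].

**(F2)** Let $P$ be the orthogonal projection of $L^2(m\,dc)$ onto $\operatorname{span}\{1,c,|c|^2\}$. Then, by [BM],

$$\|(I-P)\psi\|^2_{L^2(m)}\le C\int\frac{B}{1+|v-v_*|}\,mm_*(\Delta\psi)^2 .$$

**(F3)** Linearize the Euler system at a smooth state with $\rho,T>0$ and $u\cdot n=0$ on $\partial\Omega$. Prescribe zero data at time $t_0$, a smooth source, and a smooth normal velocity on $\partial\Omega$. If the last two vanish to infinite order on $\{t_0\}\times\partial\Omega$, there is a unique $C^\infty$ solution. This is a symmetrizable hyperbolic problem with a maximally nonnegative boundary condition and a characteristic boundary of constant multiplicity [Gu, Se].

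## 2. Collision estimates

In this section $M=M_U$, where $U$ ranges over a compact set on which $\rho,T>0$ and $0<a<1/(2T)$. Conservation of energy in a collision gives

$$e^{a|v|^2}|Q^\pm(F,G)|\le C\langle v\rangle\|F\|_a\|G\|_a.\tag{3}$$

Write $2Q(M,g)=-\nu g+Kg$, where

$$\nu=\iint BM_*\ge\nu_0\langle v\rangle,\qquad Kg=2Q^+(M,g)-M\iint Bg_* .$$

**Lemma 4.** Let $G=e^{a|v|^2}|g|$. Both terms of $e^{a|v|^2}Kg$ are bounded in absolute value by $k*G$, where $k(v)=C|v|^{-1}e^{-|v|^2/C}$. Moreover, for $R\ge1$,

$$(k*G)(v)\le CR^{-1}\langle v\rangle\sup G+C\|G\|_{L^2(|v|\le R)}.\tag{4}$$

*Proof.* Put $\omega=(v-v')/|v-v'|$. Carleman's representation gives

$$2Q^+(M,g)(v)=\frac{4\rho}{\sqrt{2\pi T}}\int\frac{g(v')}{|v-v'|}\,e^{-((v-u)\cdot\omega)^2/2T}dv' .$$

Since $|v|^2-|v'|^2=(v\cdot\omega)^2-(v'\cdot\omega)^2$ and $a<1/(2T)$, the weighted kernel is at most

$$C|v-v'|^{-1}\exp\big(-[(v\cdot\omega)^2+(v'\cdot\omega)^2]/C\big).$$

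Now use $|v-v'|=v\cdot\omega-v'\cdot\omega$. The weighted kernel of the other term is at most $Ce^{-(|v|^2+|v_*|^2)/C}$, which also suffices.

For $|v|\ge R/2$, (4) follows from $k\in L^1$. For $|v|\le R/2$ it follows from $k\in L^2$ and $\int_{|v|>R/2}k\le C/R$. ∎

Let $\mathcal S$ be the Fréchet space of smooth functions $\psi(c)$ with $\sup e^{-\beta|c|^2}|\partial^\alpha\psi|<\infty$ for all $\alpha$ and all $\beta>0$. Let $\mathcal S_\perp=\mathcal S\cap\ker P$. Define

$$\Gamma(\varphi,\psi)=m^{-1}Q(m\varphi,m\psi),\qquad L\psi=-2\Gamma(1,\psi).$$

These operators and $P$ commute with orthogonal transformations of $c$. If $m$ is replaced by $M_U$, scaling gives the operators $\Gamma_U=\rho\sqrt T\,\Gamma$ and $L_U=\rho\sqrt T\,L$.

**Lemma 5.** The map $\Gamma:\mathcal S\times\mathcal S\to\mathcal S_\perp$ is continuous. On $\mathcal S_\perp$, the semigroup $e^{-sL}$ decays exponentially in each seminorm, and $L^{-1}=\int_0^\infty e^{-sL}ds$ is continuous.

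*Proof.* A function $\psi$ lies in $\mathcal S$ exactly when $\|\partial^\alpha(m\psi)\|_a<\infty$ for all $\alpha$ and all $a<\frac12$. The first claim therefore follows from (3) and the rule $\partial Q(F,G)=Q(\partial F,G)+Q(F,\partial G)$.

Let $\psi\in\mathcal S_\perp$ and $\frac14<a<\frac12$. The function $g=me^{-sL}\psi$ solves $\partial_sg=-\nu g+Kg$, and $K$ is bounded for $\|\cdot\|_a$. By (F2), $\|g(s)\|_{L^2}\le Ce^{-\lambda s}\|g(0)\|_a$ for some $0<\lambda\le\nu_0/2$. Duhamel's formula and (4) give

$$\sup_{s\le s_1}e^{\lambda s}\|g(s)\|_a\le C_R\|g(0)\|_a+CR^{-1}\sup_{s\le s_1}e^{\lambda s}\|g(s)\|_a .$$

Taking $R$ large proves the decay of $\|g(s)\|_a$.

By difference quotients, $\partial_jg$ solves the same equation with source $2Q(\partial_jm,g)$. Its datum and its source have zero mass, momentum and energy. Induction on the number of derivatives, lowering $a$ and $\lambda$ slightly at each step, completes the proof. ∎

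## 3. Nonlinear stability in an arbitrary domain

Fix $b>0$ with $2b<a$ and $a+b<1/(2\max T^0)$. Let $M=M_{U(t,x)}$, where $U$ takes values in a fixed compact set on which $\rho,T>0$ and $a+b<1/(2T)$.

Call $\Phi=M(1+\varphi)$ *admissible* if it is $C^1$, satisfies the specular boundary condition, and

$$\begin{gathered}|\varphi|\le\min\{\tfrac12,\ C_0\varepsilon e^{b|v|^2}\},\qquad S:=D\Phi-\varepsilon^{-1}Q(\Phi,\Phi)=M(L_U\chi+r),\\ |\chi|\le\bar\chi(t,x)e^{b|v|^2},\qquad|r|\le\bar r(t,x)e^{b|v|^2},\qquad\bar\chi,\bar r\le C_0 .\end{gathered}\tag{5}$$

Then $\|\Phi-M\|_a\le C\varepsilon$ and $\|S\|_a\le C\sup(\bar\chi+\bar r)$. Put

$$\mathcal R=\sqrt\varepsilon\,\|\bar\chi\|_{L^2_{t,x}}+\|\bar r\|_{L^1_tL^2_x}.$$

**Proposition 6.** There are $\varepsilon_0,\eta_1,C>0$, depending only on $\Omega,\tau,a,b,C_0$ and the compact set, with the following property. Let $\varepsilon\le\varepsilon_0$, let $\Phi$ be admissible, and let $F_{\rm in}\ge0$ satisfy

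$$\mathfrak e_1:=\|F_{\rm in}-\Phi(0)\|_a+\varepsilon\sup(\bar\chi+\bar r)+\varepsilon^{-3/2}\big(H(F_{\rm in}|\Phi(0))^{1/2}+\mathcal R\big)\le\eta_1 .$$

Then (1) has a unique solution on $[0,\tau]$, and

$$H(F|\Phi)^{1/2}\le C\big(H(F_{\rm in}|\Phi(0))^{1/2}+\mathcal R\big),\qquad\|F-\Phi\|_a\le C\mathfrak e_1.\tag{6}$$

*Proof.* In Steps 1–3, $F$ is a solution on some interval $[0,t_*]$. We put $g=F-\Phi$ and assume $N:=\sup_t\|g\|_a\le2\eta_2$, where $\eta_2$ is a small constant.

**Step 1: entropy.** Put $f=F/\Phi$ and $\mathfrak h=\mathfrak h(F|\Phi)$. Along trajectories,

$$D\mathfrak h=\varepsilon^{-1}\big[Q(F,F)\log f-Q(\Phi,\Phi)(f-1)\big]-S(f-1).$$

Both $F$ and $\Phi$ are specular, so by (F1) integration in $(x,v)$ produces no boundary term.

To justify the logarithms, carry out the computation with $F+\sigma e^{-a|v|^2}$ in place of $F$. For fixed $\varepsilon$, this function solves (1) up to an error $O(\sigma\langle v\rangle e^{-a|v|^2})$. The error contributes $O(\sigma|\log\sigma|)$ to the entropy balance, and we let $\sigma\to0$ in the final inequality.

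Set $\mathsf p=ff_*$ and $\gamma=(f-1)(f_*-1)$. Then

$$\Delta f=(\mathsf p'-\mathsf p)-(\gamma'-\gamma).\tag{7}$$

The weak form $\int Q(F,F)\psi=\frac12\int BFF_*\Delta\psi$ gives the exact identity

$$\int\big[Q(F,F)\log f-Q(\Phi,\Phi)(f-1)\big]dv=-\frac12\int B\Phi\Phi_*\,\mathfrak h(\mathsf p|\mathsf p')+\frac12\int B(\Phi'\Phi'_*-\Phi\Phi_*)\gamma .$$

The first term on the right is at most $-\mathcal D/8$, where

$$\mathcal D=\int BMM_*\big(\sqrt{\mathsf p'}-\sqrt{\mathsf p}\big)^2 .$$

Write $\bar{\mathfrak h}=\int\mathfrak h\,dv$. Since $2b<a$, the Cauchy–Schwarz inequality gives

$$\Big(\int\langle v\rangle e^{b|v|^2}M|f-1|\,dv\Big)^2\le C\bar{\mathfrak h}\int\langle v\rangle^2e^{2b|v|^2}(F+\Phi)\,dv\le C\bar{\mathfrak h}.\tag{8}$$

By (5), $|\Phi'\Phi'_*-\Phi\Phi_*|\le C\varepsilon MM_*e^{b(|v|^2+|v_*|^2)}$. Also $B\le\langle v\rangle\langle v_*\rangle$. So by (8), the second term in the identity is at most $C\varepsilon\bar{\mathfrak h}$.

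For the source we use

$$\int M(L_U\chi)(f-1)\,dv=\frac14\int BMM_*\,\Delta\chi\,\Delta f$$

and insert (7). Because $MM_*(\mathsf p+\mathsf p')\le Ce^{-a(|v|^2+|v_*|^2)}$, the part containing $\mathsf p'-\mathsf p$ is bounded by $C\bar\chi\sqrt{\mathcal D}$. By (8), the part containing $\gamma'-\gamma$ is bounded by $C\bar\chi\bar{\mathfrak h}$, and the contribution of $r$ by $C\bar r\,\bar{\mathfrak h}^{1/2}$.

Absorbing $\sqrt{\mathcal D}$ by Young's inequality, we obtain

$$\frac{dH}{dt}\le CH+C\varepsilon\|\bar\chi\|_{L^2_x}^2+C\|\bar r\|_{L^2_x}\sqrt H .$$

This proves the first bound in (6). Since $F$ and $\Phi$ are bounded, we also have $\|g\|_{L^2}^2\le CH$.

**Step 2: geometry.** Let $(X,V)(s;x,v)$ be the billiard trajectory run backwards for time $\varepsilon s$. Fix $R\ge1$ and $0<\delta<1$. We claim that for $\varepsilon\le\varepsilon(R,\delta)$ and each $x\in\Omega$ there is a set $\mathcal G_x\subset\{|v|\le R\}$, whose complement in this ball has measure at most $CR^2\delta$, such that

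$$\int_{\mathcal G_x}\Psi(X(s;x,v))\,dv\le3(\varepsilon\delta)^{-3}\int_\Omega\Psi\,dx\qquad(\Psi\ge0,\ \ \delta\le s\le1/\delta).\tag{9}$$

If $d(x)>\varepsilon R/\delta$, there is no reflection, and we take the whole ball.

Otherwise take $\mathcal G_x=\{|v|\le R,\ |v\cdot n(x)|\ge\delta\}$. In the variable $Y=(X-x)/\varepsilon$, the domain is $\{d_\varepsilon>0\}$, where $d_\varepsilon(Y)=d(x+\varepsilon Y)/\varepsilon$ and $d$ is now the signed distance. Uniformly in $x$,

$$d_\varepsilon(Y)=d(x)/\varepsilon+n(x)\cdot Y+O(\varepsilon)\quad\text{in }C^2\text{ on bounded sets}.$$

If $v\cdot n\le-\delta$, then $d_\varepsilon$ increases along the backward ray, so $Y=-sv$.

Now consider the convex set $\mathcal C=\{|v|\le R,\ v\cdot n\ge\delta\}$. By the implicit function theorem, the ray hits the wall at a time

$$s_1(v)=\frac{d(x)}{\varepsilon\,v\cdot n}+O(\varepsilon)\quad\text{in }C^1(\mathcal C).$$

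After the reflection, $d_\varepsilon$ increases at rate at least $\delta/2$. So there is no second reflection before time $1/\delta$. Hence $Y=-sv$ if $s\le s_1$, and otherwise

$$Y=-s_1v-(s-s_1)R_{x-\varepsilon s_1v}\,v .$$

This last expression is defined on all of $\mathcal C$. In $C^1(\mathcal C)$ it equals $-sR_xv-2d(x)n(x)/\varepsilon+O(\varepsilon)$. As $\mathcal C$ is convex, for small $\varepsilon$ it is injective, with Jacobian at least $s^3/2$ in absolute value. Changing variables separately on the reflected and unreflected branches gives (9).

**Step 3: the supremum.** The function $g$ solves

$$Dg+\varepsilon^{-1}\nu g=\varepsilon^{-1}\big[Kg+Q(2(\Phi-M)+g,\ g)\big]-S.\tag{10}$$

Let $G=e^{a|v|^2}|g|$. By (3) and Lemma 4,

$$G(t,x,v)\le A+2\int_0^{t/\varepsilon}e^{-\nu_0\langle v\rangle s}(k*G)(t-\varepsilon s,X,V)\,ds,\tag{11}$$

where $A=\|g(0)\|_a+C\varepsilon\sup_t\|S\|_a+C(\varepsilon+N)N$.

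Put $I=\operatorname{ess\,sup}_{t,x}\int_{|v|\le R}G\,dv$. Then (4) and (11) give $N\le A+CN/R+C\sqrt{NI}$. Fix $R$ so large that this implies $N\le C(A+I)$.

To bound $I$, integrate (11) over $|v|\le R$. The regions $s<\delta$, $s>1/\delta$ and $v\notin\mathcal G_x$ contribute at most $C\delta N$. On the remaining region, (4) with radius $1/\delta$ gives

$$k*G\le C\delta N+C\|G(t-\varepsilon s,X,\cdot)\|_{L^2(|v|\le1/\delta)} .$$

By the Cauchy–Schwarz inequality and (9),

$$I\le CA+C\delta N+C_\delta\,\varepsilon^{-3/2}\sup_t\|g\|_{L^2}.$$

Choose $\delta$ and $\eta_2$ small, and then $\varepsilon_0$ small. All terms containing $N$ are absorbed, and Step 1 gives $N\le C\mathfrak e_1$.

**Step 4: existence, positivity and uniqueness.** Suppose $F(t_0)\ge0$ and $\|g(t_0)\|_a\le\eta_2$. By (3) and Lemma 4, the Duhamel map of (10) is a contraction of the ball $\{\sup_t\|g\|_a\le2\eta_2\}$ on $[t_0,t_0+s_0\varepsilon]$. This holds for a fixed small $s_0$, provided $\eta_2$ and $\varepsilon_0$ are small.

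The resulting $F=F_+-F_-$ has collision frequency $\iint BF_*\ge\nu_0\langle v\rangle/2$. Moreover

$$Q^+(F,F)\ge-2Q^+(M+|F-M|,\ F_-).$$

Duhamel's formula for $F$, together with (3) and Lemma 4, gives

$$\sup_t\|F_-\|_a\le C(s_0+\eta_2+\varepsilon)\sup_t\|F_-\|_a .$$

Hence $F\ge0$.

Choose $\eta_1\le\eta_2$ so small that Step 3 improves $N\le2\eta_2$ to $N\le\eta_2$. The local construction can then be repeated up to time $\tau$.

Finally, let $F,\tilde F$ be two solutions, and let $\psi=\langle v\rangle^2\operatorname{sign}(F-\tilde F)$. Energy conservation gives $(F-\tilde F)\Delta\psi\le2\langle v_*\rangle^2|F-\tilde F|$. Therefore

$$\frac d{dt}\iint\langle v\rangle^2|F-\tilde F|\le\frac{C(F,\tilde F)}\varepsilon\iint\langle v\rangle|F-\tilde F| ,$$

and uniqueness follows. ∎

## 4. The approximate solution

We now construct an admissible $\Phi$ with $\mathcal R\le C\varepsilon^2$. Corrections to the Maxwellian are regarded as functions of $(t,x)$ with values in $\mathcal S$. Bounds on them are meant in every seminorm of $\mathcal S$.

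### 4.1. The Chapman–Enskog expansion

For a smooth field $U$ and $M=M_U$, define

$$\mathcal T\varphi=M^{-1}D(M\varphi)=\big(\partial_t+(u+\sqrt Tc)\cdot\nabla_x\big)\varphi+Dc\cdot\nabla_c\varphi+\varphi\,D\log M .$$

Here $Dc$ and $D\log M$ are polynomials in $c$, linear in $\nabla_{t,x}U$. The residual of $M(1+\varphi)$ is given by

$$S/M=\mathcal T(1+\varphi)+\varepsilon^{-1}L_U\varphi-\varepsilon^{-1}\Gamma_U(\varphi,\varphi).\tag{12}$$

Put $\varphi_0=1$. Define $\varphi_1,\varphi_2,\varphi_3$, with values in $\mathcal S_\perp$, by

$$L_U\varphi_{k+1}=-(I-P)\mathcal T\varphi_k+\sum_{i+j=k+1,\ i,j\ge1}\Gamma_U(\varphi_i,\varphi_j).$$

Say that an expression has *weight* $k$ if it is a finite sum of terms $G(U)\,\partial^{\alpha_1}U\cdots\partial^{\alpha_l}U\,\psi(c)$. Here $G$ is smooth, $\psi\in\mathcal S$, the derivatives are in $(t,x)$, $|\alpha_i|\ge1$ and $\sum|\alpha_i|=k$. By Lemma 5, $\varphi_k$ has weight $k$.

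For $\varphi^{\rm CE}=\varepsilon\varphi_1+\varepsilon^2\varphi_2+\varepsilon^3\varphi_3$, the right side of (12) is

$$P\mathcal T(1+\varphi^{\rm CE})+\sum_{k=4}^6\varepsilon^{k-1}Z_k,$$

where $Z_k$ has weight $k$ and $PZ_k=0$.

Let $\mathcal A=c\otimes c-\frac13|c|^2I$ and $\mathcal B=\frac12c(|c|^2-5)$. Then

$$\varphi_1=-L_U^{-1}\big(\mathcal A:\nabla u+T^{-1/2}\mathcal B\cdot\nabla T\big).$$

Define the stress and the heat flux by

$$\Pi=p\int c\otimes c\,\varphi^{\rm CE}m\,dc=\sum_{k=1}^3\varepsilon^k\Pi_k,\qquad q=p\sqrt T\int\tfrac12c|c|^2\varphi^{\rm CE}m\,dc=\sum_{k=1}^3\varepsilon^kq_k .$$

By isotropy and positivity of $L^{-1}$, we have $\Pi_1=-\mu(T)\Sigma(u)$ and $q_1=-\kappa(T)\nabla T$, where $\mu$ and $\kappa$ are positive multiples of $\sqrt T$.

The term $P\mathcal T(1+\varphi^{\rm CE})$ encodes the five conservation laws. It is a linear combination, with coefficients smooth in $U$ and polynomial in $c$, of the left sides of

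$$\begin{aligned}p^{-1}D_up-T^{-1}D_uT+\operatorname{div}u&=0,\\ \rho D_uu+\nabla p+\operatorname{div}\Pi&=0,\\ \tfrac52\rho D_uT-D_up+\operatorname{div}q+\Pi:\nabla u&=0 .\end{aligned}\tag{13}$$

We solve (13) approximately, requiring that no mass, tangential momentum or energy cross the wall.

### 4.2. The viscous layer

Put $h=\sqrt\varepsilon$ and use $(p,u,T)$ as unknowns. A *layer profile* is a smooth function of $(t,y,z)\in[0,\tau]\times\partial\Omega\times[0,\infty)$ that decreases rapidly in $z$ together with all its derivatives.

**Lemma 7.** There are smooth functions $U_j(t,x)$ and layer profiles $\bar U_j=(\bar p_j,\ w_j+\xi_jn,\ \theta_j)$, with $w_j\cdot n=0$, $U_1=0$ and $\bar p_1=\xi_1=0$, such that

$$U^\varepsilon=U^0+\sum_{j=1}^4h^j\big[U_j(t,x)+\zeta(d/d_0)\,\bar U_j(t,y(x),d/h)\big]$$

solves (13) up to a uniform error $O(h^4)$. On $\partial\Omega$, $u^\varepsilon\cdot n=0$, and $\varepsilon^{-1}(\Pi n)_{\tan}$ and $\varepsilon^{-1}q\cdot n$ are $O(h^4)$ together with their $(t,y)$-derivatives.

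*Proof.* Insert the ansatz into (13). On layer profiles, $\nabla$ is $h^{-1}n\,\partial_z$ plus tangential derivatives. In every term that contains a layer profile, expand the other factors by Taylor's formula in $d=hz$. Each equation then splits into an outer series and a layer series in powers of $h$. By rapid decrease, Taylor remainders have the size indicated by their power of $h$, and the cutoff costs $O(h^\infty)$.

Say that a term has *index* $\le j$ if it involves only $U^0$ and the $U_i,\bar U_i$ with $i\le j$. Three observations determine the layer series.

1. Since $u^0\cdot n=0$ on $\partial\Omega$, $U_1=0$ and $\xi_1=0$, the operator $D_u$ acts on layer profiles as $\mathcal V+O(h)$, where
$$\mathcal V=\partial_t+u^0\cdot\nabla_y+\beta z\partial_z,\qquad\beta=\partial_n(u^0\cdot n)|_{\partial\Omega}.$$
The coefficient of $h^i$ in this operator has index $\le i+1$.

2. Up to terms of index $\le j-1$, the layer coefficients of $h^j$ in $\varepsilon\operatorname{div}\Pi_1$ and $\varepsilon\operatorname{div}q_1$ are $-\mu(T^0)\partial_z^2(w_j+\frac43\xi_jn)$ and $-\kappa(T^0)\partial_z^2\theta_j$.

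3. The remaining terms coming from $\Pi$ and $q$ have index $\le j-1$ at order $h^j$. For $k\ge2$ this holds because they carry a factor $h^{2k}$ and only $k+1$ derivatives. For $\varepsilon\Pi_1:\nabla u$ it holds because the coefficient of $h^i$ in $\nabla U^\varepsilon$, $i\ge0$, has index $\le i+1$.

In particular, the layer equations hold at order $h^0$. For $j=1,\dots,4$, suppose that all profiles of index $\le j-1$ are known, and proceed in three stages.

*(i) Normal velocity and pressure.* At order $h^{j-1}$, the mass equation and the normal momentum equation express $\partial_z\xi_j$ and $\partial_z\bar p_j$ as layer profiles of index $\le j-1$. Integrate them from $z=\infty$. For $j=1$ the result is zero.

*(ii) The outer term.* At order $h^j$, the outer equation is the Euler system linearized at $U^0$, with unknown $U_j$ and a source of index $\le j-1$. Solve it with $u_j\cdot n=-\xi_j|_{z=0}$. For $j=1$ the data vanish, and we take $U_1=0$.

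*(iii) Tangential velocity and temperature.* At order $h^j$, the remaining layer equations are

$$\begin{aligned}\rho^0\big(\mathcal Vw_j+(w_j\cdot\nabla)u^0\big)_{\tan}+\frac{\theta_j}{T^0}\nabla_{\tan}p^0-\mu(T^0)\partial_z^2w_j&=f_j,\\ \tfrac52\rho^0\big(\mathcal V\theta_j+\tfrac23\theta_j\operatorname{div}u^0+w_j\cdot\nabla T^0\big)-w_j\cdot\nabla p^0-\kappa(T^0)\partial_z^2\theta_j&=g_j .\end{aligned}\tag{14}$$

The coefficients are evaluated on $\partial\Omega$. The sources are layer profiles determined by $U_j,\xi_j,\bar p_j$ and terms of index $\le j-1$, and $f_1=g_1=0$.

At order $h^{j-1}$, the conditions $\varepsilon^{-1}(\Pi n)_{\tan}=0$ and $\varepsilon^{-1}q\cdot n=0$ prescribe $\partial_z(w_j,\theta_j)|_{z=0}$ in terms of index $\le j-1$. Indeed, for $k\ge2$ the terms $\varepsilon^{k-1}\Pi_k$ and $\varepsilon^{k-1}q_k$ carry a factor $h^{2k-2}$ and only $k$ derivatives. For $j=1$ these conditions are (2).

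It remains to solve the linear problems in (ii) and (iii). Extend their coefficients smoothly to $t\in[-1,\tau]$, keeping $\rho^0,T^0>0$ and $u^0\cdot n=0$. Extend the data of each problem smoothly so that they vanish for $t\le-\frac12$, and solve from zero at $t=-1$. Problem (ii) is then covered by (F3).

For (iii), follow the flow of $u^0$ on $\partial\Omega$ and multiply $z$ by $\exp(-\int\beta\,dt)$. In a moving tangent frame, (14) becomes

$$\partial_tW-A_2(t,y)\partial_z^2W+A_0(t,y)W=f,\qquad z>0,$$

where $A_2$ is positive and diagonal and $y$ is a parameter. Subtract a compactly supported lifting of the Neumann data. We obtain a standard one-dimensional parabolic system, and every $(t,y)$-derivative of its solution satisfies the homogeneous Neumann condition. Energy estimates with weights $\langle z\rangle^l$ bound all these derivatives, and the equation then bounds the $z$-derivatives. So $W$ is a layer profile.

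All coefficients of order below $h^4$ now vanish, in (13) and in the two flux conditions. By (ii), $u^\varepsilon\cdot n=0$ holds exactly. ∎

From now on $U=U^\varepsilon$. For $|\alpha|\ge1$ we have $\partial^\alpha U=O(h^{1-|\alpha|})$. So an expression of weight $k\ge1$ is $O(h^{1-k})$, and on $\partial\Omega$ the same bound holds for its $(t,y)$-derivatives. In particular,

$$\varphi^{\rm CE}=O(\varepsilon),\qquad\sum_{k=4}^6\varepsilon^{k-1}Z_k=O(\varepsilon^{3/2}),\qquad P\mathcal T(1+\varphi^{\rm CE})=O(\varepsilon^2).\tag{15}$$

### 4.3. The boundary mismatch

On $\partial\Omega$ we have $u\cdot n=0$. Thus $M$ is specular, and the reflection acts on $c$ by $c\mapsto R_yc$. "Odd" and "even" refer to this reflection. Let $o(t,y,c)$ be the odd part of $\varphi^{\rm CE}$ on $\partial\Omega$.

**Lemma 8.** The function $o$ and its $(t,y)$-derivatives are $O(\varepsilon^2)$. Moreover $P[(c\cdot n)o]=O(\varepsilon^3)$.

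*Proof.* Every bound below also holds for $(t,y)$-derivatives. Counting weights gives $\varphi_3=O(\varepsilon^{-1})$.

For $\varphi_2$, counting weights gives only $O(h^{-1})$. However, the only second derivatives of $u$ and $T$ of size $h^{-1}$ come from $\partial_z^2w_1$ and $\partial_z^2\theta_1$. So on $\partial\Omega$,

$$\mathcal T\varphi_1=-\frac{c\cdot n}{h\rho}\,L^{-1}\Big[(c\cdot n)(c\cdot\partial_z^2w_1)+T^{-1/2}(\mathcal B\cdot n)\,\partial_z^2\theta_1\Big]+O(1).$$

The bracket is odd, because $w_1$ is tangential. Hence the leading term is even. Since $\varphi_2=-L_U^{-1}(I-P)\mathcal T\varphi_1+O(1)$, the odd part of $\varphi_2$ is $O(1)$.

The moments $(\Pi_kn)_{\tan}$ and $q_k\cdot n$ depend only on the odd part of $\varphi_k$. The flux conditions of Lemma 7 therefore give

$$(\Sigma(u)n)_{\tan}=O(\varepsilon),\qquad\partial_nT=O(\varepsilon).$$

The odd part of $\varphi_1$ is

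$$-L_U^{-1}\big[(c\cdot n)\,c\cdot(\Sigma(u)n)_{\tan}+T^{-1/2}(\mathcal B\cdot n)\partial_nT\big]=O(\varepsilon).$$

Adding the three contributions gives $o=O(\varepsilon^2)$.

Finally, consider the moments of $(c\cdot n)o$ with respect to $m\,dc$.

- Against $1$, the moment is $\int(c\cdot n)\varphi^{\rm CE}m\,dc=0$.
- Against $c\cdot n$, it vanishes by parity.
- Against $c_{\tan}$ and $|c|^2$, the moments are bounded multiples of $(\Pi n)_{\tan}$ and $q\cdot n$, which are $O(\varepsilon^3)$. ∎

Define

$$\ell(t,x,c)=-\zeta(d/\varepsilon)\,o(t,y(x),c),\qquad\varphi^\sharp=\varphi^{\rm CE}+\ell .$$

Then $M(1+\varphi^\sharp)$ is exactly specular.

On $\{d\le\varepsilon\}$ we have $u\cdot n=O(\varepsilon)$, so $v\cdot n=\sqrt T\,c\cdot n+O(\varepsilon)$. Also $\nabla_{t,x}U=O(1)$. Adding $\ell$ therefore changes (12) by

$$-\varepsilon^{-1}\zeta'(d/\varepsilon)\sqrt T\,(c\cdot n)\,o+\varepsilon^{-1}L_U\ell+O(\varepsilon^2).$$

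By Lemma 8, the first two terms are $O(\varepsilon)$, are supported in $\{d\le\varepsilon\}$, and lie in $\mathcal S_\perp$ up to $O(\varepsilon^2)$. With (15) and Lemma 5, we conclude that $S/M=L_U\chi+r$, where

$$\chi=O\big(\varepsilon^{3/2}+\varepsilon\mathbf 1_{\{d\le\varepsilon\}}\big),\qquad r=O(\varepsilon^2).\tag{16}$$

### 4.4. Large velocities

Let $K_0=64/b$ and $R_\varepsilon^2=K_0\log(1/\varepsilon)$. Define

$$\varphi=\zeta(|v|/R_\varepsilon)\,\varphi^\sharp,\qquad\Phi^\varepsilon=M(1+\varphi).$$

The cutoff commutes with $D$ and with the reflection.

Since $\varphi^\sharp=O(\varepsilon)$ in $\mathcal S$, we have $|\varphi^\sharp|\le C_\beta\,\varepsilon e^{\beta|v|^2}$ for every $\beta>0$. Taking $\beta=1/(2K_0)$ gives $|\varphi|\le C\sqrt\varepsilon\le\frac12$.

The discarded part $\varphi^\flat=\varphi^\sharp-\varphi$ is supported in $|v|\ge R_\varepsilon/2$. As $\mathcal T\varphi^\sharp=O(1)$,

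$$|\varphi^\flat|+|\mathcal T\varphi^\flat|\le Ce^{b|v|^2/4}\mathbf 1_{\{|v|\ge R_\varepsilon/2\}}\le C\varepsilon^4e^{b|v|^2/2}.$$

By conservation of energy in collisions, removing $\varphi^\flat$ changes (12) by at most $C\varepsilon^3e^{b|v|^2}$. We include this change in $r$.

Thus $\Phi^\varepsilon$ is admissible. The strip $\{d\le\varepsilon\}$ has volume $O(\varepsilon)$, so (16) gives

$$\mathcal R\le C\varepsilon^2,\qquad\sup(\bar\chi+\bar r)\le C\varepsilon.\tag{17}$$

## 5. Proofs of Theorem 1 and Corollary 3

**Part (a).** Since $U^\varepsilon-U^0=O(\sqrt\varepsilon)$, we have $\|\Phi^\varepsilon-M^0\|_a\le C\sqrt\varepsilon$. By (17), $\mathfrak e_1\le\mathfrak e+C\sqrt\varepsilon$. Apply Proposition 6 with $\eta=\eta_1/2$.

**Part (b).** Taylor expansion of $M_U$ in $(p,u,T)$ gives the stated expansion for $\Phi^\varepsilon$, with error $O(\varepsilon)$ in $\|\cdot\|_a$. By (a), $\|F-\Phi^\varepsilon\|_{L^2}\le C\varepsilon^{3/2}$. This proves the expansion for $F$. The layer term is $O(\varepsilon^{3/4})$ in $L^2$.

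Suppose the data (2) are not identically zero at time $t$. Then $(w_1,\theta_1)(t)$ is not identically zero on $\{z\le1\}$. So the $L^2$ norm of $F-M^0$ over $\{d\le\sqrt\varepsilon\}\times\mathbb R^3$ is at least a constant times $\varepsilon^{3/4}$. The same norm is at most $C\varepsilon^{1/4}\|F-M^0\|_a$. Both lower bounds follow.

**Part (c).** By the Euler equations, all derivatives of $U^0$ vanish on $\{0\}\times\partial\Omega$. In Lemma 7, every term of the data of each linear problem contains a derivative of $U^0$ or a previously constructed profile. By induction, these data vanish to infinite order on $\{0\}\times\partial\Omega$, for all $z$ in the case of layer sources.

We may therefore solve each problem from zero at $t=0$ instead of $t=-1$. Then $U^\varepsilon(0)=U^0(0)$, and all layer profiles vanish to infinite order at $t=0$. Hence

$$\varphi^\sharp(0)=\varepsilon\psi+O(\varepsilon^2),$$

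where $\psi=\varphi_1(0)$ is independent of $\varepsilon$ and vanishes near $\partial\Omega$.

Add to $\varphi^\sharp$ the initial layer

$$\iota=-\varepsilon\,e^{-s(t,x)L}\psi,\qquad s(t,x)=\varepsilon^{-1}\int_0^t(\rho\sqrt T)(t',x)\,dt' .$$

It does not affect the boundary condition. In $\mathcal T\iota$, the term containing $\partial_ts$ cancels $\varepsilon^{-1}L_U\iota$. Also $\nabla_xs=O(t/\varepsilon)$. By Lemma 5, the other new terms in (12) are bounded by $C\varepsilon e^{-\lambda t/\varepsilon}e^{b|v|^2}$ for some $\lambda>0$.

We put these terms in $r$. They contribute $O(\varepsilon^2)$ to $\mathcal R$, and §4.4 applies unchanged. So (17), (a) and (b) still hold.

Now $\Phi^\varepsilon(0)=M^0(0)(1+\varphi)$ with $|\varphi|\le\min\{\frac12,\,C\varepsilon^2e^{b|v|^2}\}$. Thus

$$\|M^0(0)-\Phi^\varepsilon(0)\|_a\le C\varepsilon^2,\qquad H(M^0(0)|\Phi^\varepsilon(0))\le C\varepsilon^4 ,$$

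and so $\mathfrak e\le C\sqrt\varepsilon$. ∎

**Proof of Corollary 3.** The Euler data are constant near $\partial\Omega$, so they are compatible to all orders. By the local theory and energy estimates of [Sc], for small $\delta$ the Euler solution is smooth on $[0,\tau]$, and

$$U^0=(1,0,1)+\delta(\varrho,\mathfrak u,\vartheta)+O(\delta^2)\quad\text{in each }C^k .$$

All constants above are therefore uniform in $\delta$.

Use the construction of part (c). By the structure of the data noted there, every profile is $O(\delta)$ with all its derivatives. Each term of $U^\varepsilon-U^0$, $\varphi$, $\chi$ and $r$ contains a profile or a derivative of $U^0$, so each of their bounds gains a factor $\delta$. Hence

$$\mathfrak e_1+\|\Phi^\varepsilon-M^0\|_a\le C\delta\sqrt\varepsilon .$$

Proposition 6 gives $\|F-M^0\|_a\le C\delta\sqrt\varepsilon$. Expanding $M^0$ in $\delta$ finishes the proof. ∎

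## 6. Proof of Theorem 2

In this section $U=U^0$, $M=M^0$, $\mathfrak h=\mathfrak h(F|M)$ and $\bar{\mathfrak h}=\int\mathfrak h\,dv$. Logarithms are justified as in Step 1 of Proposition 6.

The Euler equations give

$$\Theta:=D\log M=\mathcal A:\nabla u+T^{-1/2}\mathcal B\cdot\nabla T,\qquad P\Theta=0 .$$

Put $\mathcal D=\int B\big(\sqrt{F'F'_*}-\sqrt{FF_*}\big)^2$, so that $\int Q(F,F)\log F\,dv\le-\mathcal D$. We weight the entropy by $T$. Since $T\mathfrak h$ is specular,

$$\frac d{dt}\iint T\mathfrak h\le-\frac1\varepsilon\int T\mathcal D\,dx+\iint J,\qquad J=\mathfrak h\,DT-T(F-M)\Theta.\tag{18}$$

Expanding $J$ gives

$$J=\mathfrak h\,D_uT-T(F-M)\,\mathcal A:\nabla u+\sqrt T\,c\cdot\nabla T\,\Big[\mathfrak h-(F-M)\frac{|c|^2-5}2\Big].$$

Because $\log M=-|c|^2/2+O(1)$, the bracket equals $F\log F+O(F+\langle c\rangle^2M)$. The cubic moment of $F$ has cancelled, and the entropy flux has taken its place.

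**The entropy flux.** Fix a constant $F_0\ge\max\{e,\sup M\}$ so large that $\mathfrak h\ge\frac12F(\log F+|c|^2)$ wherever $F>F_0$. Put

$$Z=|c|\,F\log F\;\mathbf 1_{\{F>F_0\}} .$$

For any $\Lambda\ge F_0$, the inequality $|c|\sqrt{\log F}\le\frac12(|c|^2+\log F)$ gives

$$Z\le\sqrt{\log\Lambda}\ \mathfrak h+|c|\,F\log F\;\mathbf 1_{\{F>\Lambda\}}.\tag{19}$$

**Two pointwise bounds.** Write $F=M(1+g)^2$ with $g\ge-1$. We claim that

$$|J|\le C\big(\mathfrak h+Z+e^{-|c|/4}\big),\tag{20}$$

$$|J+2TMg\Theta|\le C\big(\mathfrak h+Z+\langle c\rangle^3Mg^2\big).\tag{21}$$

Young's inequality $Fs\le\mathfrak h+M(e^s-1)$, with $s=\langle c\rangle^2/4$, gives

$$\langle c\rangle^2F\le C\big(\mathfrak h+e^{-|c|^2/4}\big).\tag{22}$$

Distinguishing the cases $F<e^{-|c|}$, $e^{-|c|}\le F\le F_0$ and $F>F_0$, we find

$$|c|\,|F\log F|\le C|c|e^{-|c|/2}+C\langle c\rangle^2F+Z .$$

These two bounds and the expanded form of $J$ prove (20).

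For (21), note that

$$J+2TMg\Theta=\mathfrak h\,DT-TMg^2\Theta,\qquad\mathfrak h\le CMg^2\big(1+\log_+(F/M)\big).$$

Moreover $\log_+(F/M)\le C\langle c\rangle^2+\mathbf 1_{\{F>F_0\}}\log F$, and $Mg^2\le F$ wherever $F>F_0$. This proves (21).

**Relaxation.** Fix $(t,x)$. Let $\|\cdot\|$ be the norm of $L^2(M\,dv)$, and put $g^\perp=(I-P)g$. Then $\|g\|^2\le\bar{\mathfrak h}$. As in [GS], we use the identity

$$\sqrt{MM_*}\,\Delta g=\sqrt{F'F'_*}-\sqrt{FF_*}-\sqrt{MM_*}\,(g'g'_*-gg_*).$$

The kernel in (F2) is bounded by $\min\{B,1\}$. So (F2), rescaled from $m$ to $M$, gives

$$\|g^\perp\|\le C\big(\sqrt{\mathcal D}+\|g\|^2\big)\le C\big(\sqrt{\mathcal D}+\bar{\mathfrak h}\big).\tag{23}$$

**Integration in velocity.** We claim that

$$\Big|\int J\,dv\Big|\le C\Big(\bar{\mathfrak h}+\sqrt{\mathcal D}+\int Z\,dv\Big).\tag{24}$$

This is trivial if $\bar{\mathfrak h}=0$, and it follows from (20) if $\bar{\mathfrak h}\ge\frac12$. Otherwise put $R=8\log(1/\bar{\mathfrak h})$.

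On $\{|c|>R\}$ use (20), together with $\int_{|c|>R}e^{-|c|/4}dv\le C\bar{\mathfrak h}$.

On $\{|c|\le R\}$ use (21). Since $P\Theta=0$, the linear term satisfies

$$\Big|\int_{|c|\le R}Mg\Theta\,dv\Big|\le C\|g^\perp\|+\|g\|\,\|\Theta\mathbf 1_{\{|c|>R\}}\|\le C\big(\|g^\perp\|+\bar{\mathfrak h}\big).$$

The quadratic term satisfies

$$\int_{|c|\le R}\langle c\rangle^3Mg^2\,dv\le C\|g\|^2+CR^3\|g^\perp\|^2\le C\big(\bar{\mathfrak h}+\|g^\perp\|\big),$$

because $R^3\|g^\perp\|\le R^3\bar{\mathfrak h}^{1/2}\le C$. With (23), this proves (24).

**Conclusion.** Insert (24) and (19) into (18), and absorb $\sqrt{\mathcal D}$ by Young's inequality. Gronwall's lemma gives

$$\sup_tH(F|M)\le Ce^{C\sqrt{\log\Lambda}}\Big(E+\iiint_{F>\Lambda}|c|\,F\log F\,dv\,dx\,dt\Big).$$

Mass and energy are conserved, and by (22) they are bounded by a constant at $t=0$. By the Cauchy–Schwarz inequality, the last integral is at most

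$$C\Big(\iiint_{F>\Lambda}F\log^2F\Big)^{1/2}\le C\Lambda^{-(p-1)/4}\|F\|_{L^p}^{p/2}.$$

The choice $\Lambda=F_0\big[(2+\|F\|_{L^p})^{p/2}/E\big]^{4/(p-1)}$ proves the theorem. ∎
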